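\documentclass[12pt]{report}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\pp}{\mathfrak p}
\newcommand{\BP}{\mathbb P}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BF}{\mathbb F}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}

\begin{document}

\begin{center}
{\LARGE\bf \'Etale Patching and the Bass--Quillen\\[2mm]
Conjecture for Semistable Rings}
\end{center}
\begin{center}
Claude\\
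Autonomous unpublished manuscript
\end{center}

\setcounter{chapter}{-1}
\tableofcontents

\chapter{Introduction}

Let $A$ be a commutative Noetherian ring. A finitely generated projective
$A[T]$-module $P$ is called \emph{extended} if
$P\simeq (P/TP)\otimes_A A[T]$. Much of the theory of projective modules and
complete intersections in $A[T]$ starts from the fact that this holds for
every $P$ when $A$ is regular and contains a field. The solution of Nori's
question by Bhatwadekar and Keshari \cite{BK,Ke} is an example: it combines
that fact with the local-global method of Quillen. Whether the field is
needed is a problem raised by Bass \cite{Bass} and by Quillen \cite{Q}.

\begin{conjecture}[Bass--Quillen]\label{conj}
If $A$ is a regular ring, then every finitely generated projective
$A[T]$-module is extended.
\end{conjecture}

Quillen's patching theorem says that $P$ is extended as soon as it is so
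Zariski locally on $\Spec A$. Hence one may take $A$ to be a regular local
ring $(A,\mm)$. Quillen \cite{Q} and Suslin \cite{Su} settled the case
$\dim A\le2$. In higher dimension, the basic result is due to Lindel
\cite{Li} and Popescu \cite{Po2}.

\begin{theorem}\label{LP}
Conjecture \ref{conj} holds for a regular local ring $(A,\mm)$ which
contains a field, or whose residue characteristic $p$ does not belong to
$\mm^2$.
\end{theorem}

There remains the \emph{ramified} case, $0\neq p\in\mm^2$. Lindel's method
extends to smooth algebras over ramified discrete valuation rings, and Rao
\cite{Rao} proved the conjecture in dimension $3$ for $p\neq2,3$. The survey
\cite{Ce} gives a fuller account. Lindel's method compares $A$ with a
polynomial ring, so it gives nothing at a singular point of the special
fibre. The singularities met most often in arithmetic are normal crossings,
and this leads to the following question.

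\begin{question}
Let $V$ be a discrete valuation ring with uniformizer $\pi$. Call a
$V$-algebra \emph{semistable} if, \'etale locally, it is smooth over
$V[x_1,\ldots,x_r]/(x_1\cdots x_r-\pi)$ for some $r\ge1$. Does Conjecture
\ref{conj} hold for semistable $V$-algebras?
\end{question}

The {\bf main result} of this paper (\ref{main}) shows that it does. It also
allows multiplicities in the special fibre. Here are two special cases.

\begin{theorem}\label{A}
Every finitely generated projective $A[T_1,\ldots,T_m]$-module is extended
from $A$ in each of the following cases.

$(1)$ $A$ is a semistable algebra over a discrete valuation ring.

$(2)$ $A$ is a regular local ring of residue characteristic $p>0$ in which
$$p=u\,x_1^{a_1}\cdots x_r^{a_r},$$
where $u$ is a unit, $x_1,\ldots,x_r$ are part of a regular system of
parameters, the $a_i$ are positive, and $a_1$ is prime to $p$.
\end{theorem}

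No condition is imposed on the dimension, on the rank, on the residue field
or on the size of $p$. For instance, all finitely generated projective
modules over
$$\big(\BZ_2[[x_1,\ldots,x_d]]/(2-x_1\cdots x_d)\big)[T_1,\ldots,T_m]$$
are free.

The proof depends on a second result (\ref{etale}), which has nothing to do
with regularity. It says that Quillen's patching theorem is true for the
\'etale topology.

\begin{theorem}\label{B}
Let $A\to A'$ be a faithfully flat \'etale homomorphism of Noetherian rings
and let $P$ be a finitely generated projective $A[T]$-module. If
$P\otimes_AA'$ is extended from $A'$, then $P$ is extended from $A$.
\end{theorem}

The stable counterpart, \'etale descent for the groups $NK_i$, is a theorem
of van der Kallen \cite{vdK}. It rests on an action of Witt vectors, which is
not available for modules of a fixed rank. Theorem \ref{B} has the following
consequence (\ref{complete}).

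\begin{theorem}\label{C}
Conjecture \ref{conj} holds for all regular rings if it holds for the
complete regular local rings with residue field $\overline{\BF}_p$, for all
primes $p$.
\end{theorem}

We do not prove Conjecture \ref{conj} in general. The cases that escape our
argument are described in (\ref{open}).

Three ideas are taken from earlier work. Extending a bundle on the projective
line across a finite \'etale divisor, and then comparing two sections, is a
device of Fedorov and Panin \cite{FP} from the Grothendieck--Serre problem.
The descent of a module along a contracted line in (\ref{down}) is modelled on
the pyramidal descent of Gubeladze \cite{Gu}. The last step of (\ref{smooth})
is Lindel's argument with \'etale neighbourhoods \cite{Li}.

The paper is arranged as follows. Chapter 1 fixes notation and lists the
results that we quote. Chapter 2 is devoted to the \'etale patching
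principle, and Chapter 3 to the main theorem. In Chapter 4 we deduce Theorem
\ref{C} and discuss what is left open.

\chapter{Preliminaries}

Rings are commutative and Noetherian, and projective modules are finitely
generated. A homomorphism is \emph{regular} if it is flat with geometrically
regular fibres.

\begin{notation}
Let $P$ be a projective $A[T]$-module, $S$ an $A$-algebra and $\varphi\in S$.
We write $P(\varphi)$ for the base change of $P$ along the $A$-algebra map
$A[T]\to S$, $T\mapsto\varphi$. If $P$ is the image of an idempotent matrix
$e(T)$, then $P(\varphi)$ is the image of $e(\varphi)$. The same notation is
used for a function $\varphi$ on an $A$-scheme.
\end{notation}

\begin{definition}
A ring $A$ \emph{satisfies BQ} if every projective $A[T]$-module is extended.
\end{definition}

The next two statements are due to Quillen \cite{Q}. The second one
globalizes a theorem of Horrocks.

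\begin{theorem}\label{patch}
A projective $A[T]$-module $P$ is extended if $P\otimes_AA_\mm$ is extended
for every maximal ideal $\mm$ of $A$.
\end{theorem}

\begin{theorem}\label{horrocks}
Let $S$ be a ring. The restriction to $\mathbb A^1_S$ of a vector bundle on
$\BP^1_S$ is extended from $S$.
\end{theorem}

\begin{corollary}\label{sections}
Let $\mathcal E$ be a vector bundle on $\BP^1_S$ and let $c\in S$. The
restrictions of $\mathcal E$ to the sections $c$ and $\infty$ are isomorphic.
\end{corollary}

\begin{proof}
Both sections lie in the complement of the section $c+1$. This complement is
an affine line over $S$, and (\ref{horrocks}) applies to it.
\end{proof}

The following lemma is essentially due to Roitman \cite{Ro}.

\begin{lemma}\label{roitman}
A ring $A$ satisfies BQ if and only if every projective $A[T]$-module $P$ with
$P/TP$ free is itself free. If $A$ satisfies BQ, so does every localization
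of $A$.
\end{lemma}

\begin{proof}
Clearly BQ implies the second condition. Assume the second condition, and let
$P$ be a projective $A_\Sigma[T]$-module with $P/TP$ free, where $\Sigma$ is
a multiplicative set. Then $P$ is the image of an idempotent matrix $e(T)$
with $e(0)=\operatorname{diag}(I_n,0)$. For a suitable $s\in\Sigma$, the
matrix $e(sT)$ comes from an idempotent matrix over $A[T]$ with the same
constant term. So $P(sT)$ is free, and hence $P$ is free. Thus the second
condition passes to localizations. For a local ring it is the same as BQ.
Both assertions now follow from (\ref{patch}).
\end{proof}

The next result is due to Quillen and Suslin (see \cite{Lam}, Chapter V,
\S3).

\begin{theorem}\label{dim2}
If $A$ is regular of dimension at most $2$, then every projective
$A[T_1,\ldots,T_m]$-module is extended from $A$.
\end{theorem}

By (\ref{roitman}), every localization of a polynomial ring over such a ring
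satisfies BQ. We also need a theorem of Bhatwadekar, Lindel and Rao
\cite{BLR}.

\begin{theorem}\label{BLR}
Let $D$ be a ring of dimension $d$. A projective module of rank $>d$ over
$D[X_1,\ldots,X_l,Y_1^{\pm1},\ldots,Y_m^{\pm1}]$ has a free direct summand of
rank $1$.
\end{theorem}

The following result is due to Popescu: see \cite{Po1} for $(1)$ and
\cite{Po3} for $(2)$.

\begin{theorem}\label{popescu}
$(1)$ If $A\to A'$ is regular, then $A'$ is a filtered direct limit of smooth
$A$-algebras.

$(2)$ Every regular local ring is a filtered direct limit of regular local
rings essentially of finite type over $\BZ$.
\end{theorem}

Note that BQ passes to filtered direct limits, because an idempotent matrix
is defined at a finite stage. Regularity of a homomorphism will be checked by
Andr\'e's theorem \cite{An}, in the following form.

\begin{theorem}\label{andre}
A flat local homomorphism with excellent source and geometrically regular
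closed fibre is regular.
\end{theorem}

Finally, we recall two standard facts (see \cite{St}, Tags 05E5 and 00UE).

\begin{theorem}\label{glue}
Let $S\to S'$ be flat and let $w\in S$ be such that $S/wS\simeq S'/wS'$. Then
base change is an equivalence from projective $S$-modules to triples
consisting of a projective $S_w$-module, a projective $S'$-module and an
isomorphism between them over $S'_w$.
\end{theorem}

\begin{theorem}\label{standard}
Near any given prime, an \'etale $A$-algebra has the form
$(A[\lambda]/(\psi))_h$, where $\psi$ is monic and its derivative $\psi'$ is
invertible in this ring.
\end{theorem}

\chapter{\'Etale Patching Principle}

The aim of this chapter is Theorem \ref{etale}. We start with a criterion for
a bundle to descend along the contraction of a family of lines. It will be
used again in Chapter 3.

\begin{lemma}\label{contract}
Let $B$ be a ring and let $a,b\in B$, at least one of them a non-zero divisor.
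Put $J=(a,b)$. Let $X\subset\BP^1_B$ be defined by $aY_1=bY_0$, and let
$E=\BP^1_{B/J}$ be the closed subscheme of $X$ defined by $J$. Let $\CP$ be a
vector bundle on $X$ whose restriction to $E$ is pulled back from $B/J$. Then
$Q=H^0(X,\CP)$ is a projective $B$-module and $\CP$ is the pull-back of $Q$.
\end{lemma}

\begin{proof}
The assertion is local on $\Spec B$, so let $B$ be local. If $J=B$, then
$X=\Spec B$ and there is nothing to prove. Otherwise
$\CP|_E\simeq\CO_E^n$.

The form $aY_1-bY_0$ is a non-zero divisor. The exact sequence
$$0\to\CO_{\BP^1}(-1)\to\CO_{\BP^1}\to\CO_X\to0$$
therefore gives $H^0(X,\CO_X)=B$. Since $X$ is a union of two affine open
sets, $H^1$ is right exact on coherent sheaves.

The sheaf $J\CP/J^2\CP$ is a quotient of $(\CP/J\CP)^2=\CO_E^{2n}$, so its
$H^1$ vanishes. The map $(a,b):(J\CP)^2\to J^2\CP$ is surjective. Hence both
maps in
$$H^1(J\CP)^2\to H^1(J^2\CP)\to H^1(J\CP)$$
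are surjective, that is, $H^1(J\CP)=JH^1(J\CP)$. This module is finitely
generated, so it is zero by Nakayama's lemma.

Consequently a basis of $\CP|_E$ lifts to a map $\CO_X^n\to\CP$. It is an
isomorphism along the closed fibre. As $X$ is proper over the local ring $B$,
it is an isomorphism everywhere. Thus $\CP$ is free and $Q\simeq B^n$.
\end{proof}

The next lemma is a form of Quillen's lemma on clearing denominators
\cite{Q}.

\begin{lemma}\label{connection}
Let $S$ be a ring, $h\in S$, and let $P$ be a projective $S[T]$-module such
that $P_h$ is extended. Then there exist $N\ge2$ and an isomorphism
$$\Theta:P(X+h^NY)\longrightarrow P(X)$$
of $S[X,Y]$-modules which is the identity modulo $h^2Y$.
\end{lemma}

\begin{proof}
Let $P$ be the image of an idempotent matrix $e(T)$. Choose an isomorphism
$\alpha(T)$ from $P_h$ to $(P/TP)_h[T]$. Then $\alpha(X)^{-1}\alpha(X+Y)$ is
an isomorphism $P(X+Y)\to P(X)$ over $S_h[X,Y]$, and it is the identity modulo
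$Y$. This map and its inverse are given by matrices $U,U'$, congruent to
$e(X)$ modulo $Y$, such that
$$U=e(X)Ue(X+Y),\qquad U'=e(X+Y)U'e(X),$$
$$UU'=e(X),\qquad U'U=e(X+Y).$$
Replace $Y$ by $h^iY$ with $i$ large. Then $U,U'$ lift to matrices over
$S[X,Y]$ congruent to $e(X)$ modulo $Y$. The errors in the four equations are
divisible by $Y$ and are killed by a power of $h$. So they disappear after
another substitution of the same kind. Finally replace $Y$ by $h^2Y$.
\end{proof}

We now come to the main step. We shall spread $P$ out to a family
$P(f(\lambda)T)$ on the projective line, and extend the family across the
poles of $f$.

\begin{proposition}\label{family}
Let $A$ be a ring, let $\psi\in A[\lambda]$ be monic of positive degree, and
let $h\in A[\lambda]$ be a multiple of $\psi'$. Let $P$ be a projective
$A[T]$-module which becomes extended over $(A[\lambda]/(\psi))_h$. Then there
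is an integer $N\ge2$ with the following property. Write
$$h^{N+2}=q\psi+\rho,\qquad \deg\rho<\deg\psi .$$
If $c\in A$ and $\psi(c)$ is a unit, then the $A[T]$-module
$P\big(\rho(c)\psi(c)^{-1}T\big)$ is extended.
\end{proposition}

\begin{proof}
Let $S=A[\lambda]/(\psi)$. Take $N$ and $\Theta$ from (\ref{connection}),
applied to $P\otimes_AS$ and the image of $h$ in $S$.

Put $B=A[T,\lambda]$ and $J=(h^2,\psi)B$. Let $X\subset\BP^1_B$ be defined by
$h^2Y_1=\psi Y_0$, and let $E$ be as in (\ref{contract}). The two standard
charts of $X$ have rings
$$B_0=B[w]/(h^2w-\psi),\qquad B_1=B[v]/(\psi v-h^2),$$
and $vw=1$ on their intersection. Define
$$f=h^Nv-q\in B_1 .$$
Where $\psi$ is invertible, $X$ coincides with $\Spec B$ and $f=\rho/\psi$.
The rest of the proof has three steps.

\paragraph{Step 1:}
Let $\widehat B_0$ be the $w$-adic completion of $B_0$. We show that $\psi$
has a root $\theta\in\widehat B_0$ with $h(\theta)=\varepsilon h(\lambda)$
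for a unit $\varepsilon$.

Write $h=\psi'h_1$ and
$\psi(\lambda+\delta)=\psi+\psi'\delta+\delta^2G(\lambda,\delta)$. For
$\delta=hh_1\zeta$, the relation $\psi=h^2w$ gives
$$\psi(\lambda+\delta)=h^2\big(w+\zeta+h_1^2\zeta^2G(\lambda,hh_1\zeta)\big).$$
By Hensel's lemma, the expression in parentheses has a zero
$\zeta\in w\widehat B_0$. Put $\theta=\lambda+hh_1\zeta$. Then
$\psi(\theta)=0$, and $h(\theta)-h(\lambda)$ is a multiple of $h\zeta$. Hence
$h(\theta)=\varepsilon h$ with $\varepsilon\in1+w\widehat B_0$.

\paragraph{Step 2:}
We extend $P(fT)$ from $\Spec B_1$ to $X$, and descend it to $B$.

The root $\theta$ defines an $A$-algebra map $S\to\widehat B_0$. Extend it to
$S[X,Y]\to\widehat B_0[1/w]$ by
$$X\mapsto -qT,\qquad Y\mapsto \varepsilon^{-N}T/w .$$
Then $X+h(\theta)^NY$ goes to $fT$. So $\Theta$ gives an isomorphism
$$P(fT)\simeq P(-qT)\quad\text{over }\widehat B_0[1/w],$$
which is the identity modulo $h^2$. By (\ref{glue}), the module $P(fT)$ over
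$B_0[1/w]$ and the module $P(-qT)$ over $\widehat B_0$ patch to a projective
$B_0$-module. Together with $P(fT)$ over $B_1$, it defines a vector bundle
$\CP$ on $X$.

Since $N\ge2$, we have $f\equiv-q$ modulo $J$. So, modulo $J$, all three
pieces are equal to $P(-qT)$ and both patching maps are the identity. By
(\ref{glue}) for $B_0/JB_0$, the bundle $\CP|_E$ is the pull-back of the
$B/J$-module $P(-qT)$. The polynomial $\psi$ is a non-zero divisor. Therefore
(\ref{contract}) gives a projective $B$-module $Q$ with
$$Q_\psi\simeq P\big((\rho/\psi)T\big).$$

\paragraph{Step 3:}
As $\psi$ is monic and $\deg\rho<\deg\psi$, the function $\rho/\psi$ is
regular on the complement of $\{\psi=0\}$ in $\BP^1_{A[T]}$, and it vanishes
along $\lambda=\infty$. Patch the bundle $P((\rho/\psi)T)$ on this open set
with $Q$ on $\mathbb A^1_{A[T]}$. We get a vector bundle on $\BP^1_{A[T]}$.
Its restriction to $\lambda=\infty$ is $(P/TP)\otimes_AA[T]$, and its
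restriction to $\lambda=c$ is $P(\rho(c)\psi(c)^{-1}T)$. These are isomorphic
by (\ref{sections}).
\end{proof}

\begin{theorem}[\'Etale Patching Principle]\label{etale}
Let $A\to A'$ be faithfully flat and \'etale, and let $P$ be a projective
$A[T]$-module. If $P\otimes_AA'$ is extended, then $P$ is extended.
\end{theorem}

\begin{proof}
By (\ref{patch}), we may assume that $A$ is local, with maximal ideal $\mm$
and residue field $k$. Localize $A'$ near a prime over $\mm$. By
(\ref{standard}), we may assume that $A'=(A[\lambda]/(\psi))_h$ and
$A'/\mm A'\neq0$. Replacing $h$ by $h\psi'$ does not change $A'$, so we take
$h$ to be a multiple of $\psi'$.

\emph{Case 1. The field $k$ has more than $2\deg\psi$ elements.}
Let $\rho$ be as in (\ref{family}). Since $A'/\mm A'\neq0$, no power of $h$
lies in $(\mm,\psi)$. Hence $\rho$ is non-zero modulo $\mm$. So there is
$c\in A$ such that $\rho(c)$ and $\psi(c)$ are units. By (\ref{family}),
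$P(uT)$ is extended for the unit $u=\rho(c)/\psi(c)$. Applying the
automorphism $T\mapsto u^{-1}T$, we see that $P$ is extended.

\emph{Case 2. The field $k$ is finite.}
Choose a monic $\phi\in A[\lambda]$, irreducible modulo $\mm$, of degree
$e\ge2$ with $|k|^e>2\deg\psi$. The ring $A_1=A[\lambda]/(\phi)$ is local and
finite \'etale over $A$. By Case 1, applied to $A_1\to A'\otimes_AA_1$, the
module $P\otimes_AA_1$ is extended. Since $\phi'$ is a unit in $A_1$, it has
a multiple $g$ with $g\equiv1$ modulo $\phi$. Apply (\ref{family}) to the
pair $(\phi,g)$. The remainder is $1$, and $\phi(0)$ is a unit. Hence
$P(\phi(0)^{-1}T)$ is extended, and so is $P$.
\end{proof}

\begin{remark}\label{local}
Let $A$ be local and let $A'$ be the local ring of an \'etale $A$-algebra at a
prime over the maximal ideal. If $A'$ satisfies BQ, so does $A$. Indeed, an
isomorphism over $A'[T]$ is already defined over some \'etale $A$-algebra with
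a prime over the maximal ideal, and such an algebra is faithfully flat.
\end{remark}

\chapter{Main Theorem}

In this chapter $V$ is a discrete valuation ring with residue field $k$.

\begin{definition}
A \emph{monomial algebra} over $V$ is a ring of the form
$$M=V[x_1,\ldots,x_r,\,u_1^{\pm1},\ldots,u_s^{\pm1},\,z_1,\ldots,z_l]\big/
\big(x_1^{a_1}\cdots x_r^{a_r}u_1^{g_1}\cdots u_s^{g_s}-\pi\big).$$
Here $\pi$ is a uniformizer of $V$, $r\ge1$, $s,l\ge0$, the $a_i$ are
positive integers and the $g_j$ are integers.
\end{definition}

Such a ring is a regular domain. Indeed, $M$ is flat over $V$. After a change
of monomial coordinates, $M[1/\pi]$ is a mixed polynomial and Laurent
polynomial ring over a field obtained by adjoining a root of $\pi$. A prime
containing $\pi$ contains some $x_i$. This element is a non-zero divisor, and
$M/x_iM$ is a mixed polynomial and Laurent polynomial ring over $k$.

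We first prove BQ for monomial algebras. Two preparatory results are needed.

\begin{lemma}\label{lift}
Let $\Lambda=V[X_1,\ldots,X_l,Y_1^{\pm1},\ldots,Y_m^{\pm1}]$ and
$\overline\Lambda=\Lambda\otimes_Vk$. Then
$\GL_n(\Lambda)\to\GL_n(\overline\Lambda)$ is surjective for every $n\ge1$.
\end{lemma}

\begin{proof}
A unit of $\overline\Lambda$ is a constant times a monomial in the $Y_j$, so
it lifts to a unit. It is therefore enough to lift a matrix $g$ of determinant
$1$.

The ring $D=V\times_kV$ is finite over $V$, of dimension $1$, and
$\Lambda\times_{\overline\Lambda}\Lambda=D[X,Y^{\pm1}]$. By Milnor patching
(\cite{Mi}, \S2),
$$Q=\{(v_1,v_2)\in\Lambda^n\times\Lambda^n:\ \overline v_1=g\,\overline v_2\}$$
is a projective $D[X,Y^{\pm1}]$-module of rank $n$. Its determinant is trivial
because $\det g=1$. By (\ref{BLR}), $Q$ is the sum of a free module and a
module of rank $1$. The latter is the determinant, so $Q$ is free. A basis of
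$Q$ is a pair $g_1,g_2\in\GL_n(\Lambda)$ with
$\overline g_1=g\,\overline g_2$. Then $g_1g_2^{-1}$ lifts $g$.
\end{proof}

\begin{proposition}\label{down}
Let $B$ be a ring and $a,b\in B$, with $a$ a non-zero divisor. Put
$$A=B[y]/(ay-b),\qquad C=B/(a,b),$$
so that $A/aA=C[y]$. Let $P$ be a projective $A$-module of rank $n$. Assume
that

$(1)$ $P_y$ and $P/aP$ are free;

$(2)$ the map $\GL_n(A_y)\to\GL_n(C[y^{\pm1}])$ is surjective.

\noindent Then $P\simeq Q\otimes_BA$ for a projective $B$-module $Q$.
\end{proposition}

\begin{proof}
Let $X$ and $E$ be as in (\ref{contract}). The chart $Y_0\neq0$ of $X$ is
$\Spec A$, and it meets the chart $Y_1\neq0$ in $\Spec A_y$.

Choose bases of $P/aP$ and of $P_y$. By $(2)$, we can change the second basis
so that the two agree over $C[y^{\pm1}]$. Use the basis of $P_y$ to patch $P$
with the free module on the chart $Y_1\neq0$. We obtain a vector bundle $\CP$
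on $X$. The chosen bases patch to a basis of $\CP|_E$. By (\ref{contract}),
$\CP$ is pulled back from $B$, and hence so is $P$.
\end{proof}

\begin{proposition}\label{monomial}
Every monomial algebra $M$ satisfies BQ.
\end{proposition}

\begin{proof}
We use induction on $a_1+\cdots+a_r$.

Suppose that $r=1$. After a change of the coordinates $u_j$, at most one of
them occurs in the equation. Then $M$ is a localization of a polynomial ring
over a monomial algebra of dimension at most $2$. The result follows from
(\ref{dim2}) and (\ref{roitman}).

Suppose that $r\ge2$, and number the variables so that $a_1\ge a_2$. Let
$M'$ be the algebra with variables $x_1,x_2',x_3,\ldots,x_r,u^{\pm1},z$ and
equation
$$x_1^{a_1-a_2}\,{x_2'}^{\,a_2}\,x_3^{a_3}\cdots x_r^{a_r}\,u^g=\pi,$$
where $u^g=u_1^{g_1}\cdots u_s^{g_s}$. It is a monomial algebra; if
$a_1=a_2$, then $x_1$ is counted among the variables $z$. We have
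$$M=M'[x_2]/(x_1x_2-x_2').$$
The ring $M[1/x_2]$ is also a monomial algebra, with $x_2$ counted among the
variables $u$. For both $M'$ and $M[1/x_2]$, the sum of the exponents has
dropped by $a_2$. So both satisfy BQ.

Let $P$ be a projective $M[T]$-module with $P/TP$ free. By (\ref{roitman}), it
is enough to show that $P$ is free. We apply (\ref{down}) with
$$B=M'[T],\quad a=x_1,\quad b=x_2',\quad y=x_2,\quad A=M[T].$$

The module $P_y$ is free, since $M[1/x_2]$ satisfies BQ. The module $P/aP$ is
free, since
$$M/x_1M=k[x_2,x_3,\ldots,x_r,u^{\pm1},z]$$
satisfies BQ by (\ref{dim2}) and (\ref{roitman}). This is condition $(1)$.

For condition $(2)$, put
$\Lambda=V[x_2^{\pm1},x_3,\ldots,x_r,u^{\pm1},z,T]$. Then
$C[y^{\pm1}]=\Lambda\otimes_Vk$, and the reduction map
$\Lambda\to C[y^{\pm1}]$ factors through $A_y$. So $(2)$ follows from
(\ref{lift}).

Thus $P$ comes from a projective $M'[T]$-module. The latter is extended from
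$M'$. Hence $P$ is extended from $M$, and it is free because $P/TP$ is.
\end{proof}

\begin{remark}
We explain why (\ref{etale}) is needed to go further. Lindel's argument passes
BQ from a local ring to an \'etale neighbourhood \emph{with the same residue
field}. For a smooth algebra over a field, one arranges this by letting a free
coordinate generate the residue field. Now consider the generic point of an
intersection of components of the special fibre of a semistable scheme. Every
local parameter there is one of the $x_i$, so no coordinate is free, while the
residue field can be an arbitrary separable function field. We shall enlarge
$V$ until the residue extension disappears, and then return by \'etale
patching.
\end{remark}

\begin{proposition}\label{smooth}
Every smooth algebra over a monomial algebra satisfies BQ.
\end{proposition}

\begin{proof}
By (\ref{patch}), it is enough to treat the local rings $(R,\mm)$ of such
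algebras. We use induction on $\dim R$, for all discrete valuation rings $V$
at once. The ring $R$ is regular. If $\pi\notin\mm$, it contains a field and
(\ref{LP}) applies. So let $\pi\in\mm$.

After adding variables $z$, we may assume that $R$ is a local ring of an
\'etale algebra over a monomial algebra $M$. Let $\pp$ be the inverse image of
$\mm$ in $M$ and put $R_0=M_\pp$. Let $\kappa_0\subset\kappa$ be the residue
fields of $R_0$ and $R$. This extension is finite and separable.

\paragraph{Step 1:}
We reduce to the case where $\kappa_0$ is finite over $k$.

Among the variables $x_i,u_j,z_h$, choose a set $t$ whose image is a
transcendence basis of $\kappa_0$ over $k$. Then $\pp\cap V[t]=(\pi)$, so
$R_0$ is an algebra over the discrete valuation ring $V_1=V[t]_{(\pi)}$. Since
$\pi\in\pp$, some $x_i$ lies in $\pp$, and this variable does not belong to
$t$. Let $\tau$ be the part of the defining monomial involving the variables
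in $t$. It is a unit of $V_1$. Hence $M\otimes_{V[t]}V_1$ is a monomial
algebra over $V_1$, for the uniformizer $\pi/\tau$. We replace $V$ by $V_1$.

\paragraph{Step 2:}
We reduce to the case $\kappa=\kappa_0$.

Let $k'$ be the separable closure of $k$ in $\kappa$. The extension
$\kappa/\kappa_0k'$ is both separable and purely inseparable, so
$\kappa=\kappa_0k'$. Let $V'$ be a discrete valuation ring, finite and \'etale
over $V$, with residue field $k'$. Let $R'$ and $R_0'$ be the localizations of
$R\otimes_VV'$ and $R_0\otimes_VV'$ at the kernels of their natural maps to
$\kappa$. Both have residue field $\kappa$. The ring $R_0'$ is a local ring of
the monomial $V'$-algebra $M\otimes_VV'$, and $R'$ is a local ring of an
\'etale $R_0'$-algebra. Also $\dim R'=\dim R$. By (\ref{local}), it suffices
to prove BQ for $R'$. We replace $R_0\to R$ by $R_0'\to R'$.

\paragraph{Step 3:}
Let $\mm_0$ be the maximal ideal of $R_0$. By (\ref{standard}) and a
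translation of $\lambda$, the ring $R$ is the localization of
$R_0[\lambda]/(\psi)$ at $(\mm_0,\lambda)$, where
$$\psi=c_0+c_1\lambda+\cdots,\qquad c_0\in\mm_0,\quad c_1\in R_0^* .$$
Modulo $c_0$, the polynomial $\psi$ is $\lambda$ times an element which is a
unit at $(\mm_0,\lambda)$. Hence $R_0/c_0R_0\simeq R/c_0R$.

Let $P$ be a projective $R[T]$-module. The local rings of $R_{c_0}$ have
dimension less than $\dim R$. By induction and (\ref{patch}), $P_{c_0}$ is
extended. It is then free, as $P/TP$ is free. By (\ref{glue}), we can patch
$P$ with a free $(R_0)_{c_0}[T]$-module. This gives a projective
$R_0[T]$-module $Q$ with $Q\otimes_{R_0}R\simeq P$. By (\ref{monomial}) and
(\ref{roitman}), $Q$ is free. So $P$ is free.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $A$ be a ring. Assume that every maximal ideal of $A$ has an \'etale
neighbourhood $A\to A'$ such that $A'$ receives a regular homomorphism from a
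monomial algebra over some discrete valuation ring. Then every projective
$A[T_1,\ldots,T_m]$-module is extended from $A$.
\end{theorem}

\begin{proof}
The hypothesis passes to polynomial rings over $A$. So, by induction on $m$,
it is enough to show that $A$ satisfies BQ. By (\ref{popescu}), each $A'$ is a
filtered direct limit of smooth algebras over a monomial algebra. Hence $A'$
satisfies BQ, by (\ref{smooth}). Finitely many of the $A'$ cover $\Spec A$.
Their product is faithfully flat and \'etale over $A$, and (\ref{etale})
completes the proof.
\end{proof}

\paragraph{Proof of Theorem \ref{A}.}
Part $(1)$ is a special case of (\ref{main}).

For $(2)$, let $A'=A[y]/(y^{a_1}-u)$. This is a faithfully flat finite \'etale
$A$-algebra, since $a_1$ is invertible in $A$. In $A'$ we have
$p=(yx_1)^{a_1}x_2^{a_2}\cdots x_r^{a_r}$. So $X_1\mapsto yx_1$ and
$X_i\mapsto x_i$ for $i\ge2$ define a homomorphism to $A'$ from
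$$M=\BZ_{(p)}[X_1,\ldots,X_r]/(X_1^{a_1}\cdots X_r^{a_r}-p).$$
Every maximal ideal $\mm'$ of $A'$ lies over $\mathfrak n=(X_1,\ldots,X_r)$.
The ring $M_{\mathfrak n}$ is excellent and regular, with regular system of
parameters $X_1,\ldots,X_r$ and residue field $\BF_p$. These parameters map to
part of a regular system of parameters of $A'_{\mm'}$. Hence
$M_{\mathfrak n}\to A'_{\mm'}$ is flat and its closed fibre is regular. The
fibre is geometrically regular, because $\BF_p$ is perfect. By (\ref{andre}),
$M\to A'$ is regular. Now apply (\ref{main}). \hfill$\square$

\chapter{Some Auxiliary Results}

We record two consequences of (\ref{etale}) which are independent of Chapter
3. The first one extends the patching principle beyond \'etale maps.

\begin{theorem}\label{regular}
Let $A\to A'$ be a faithfully flat regular homomorphism and let $P$ be a
projective $A[T]$-module. If $P\otimes_AA'$ is extended, then $P$ is extended.
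In particular, an excellent local ring satisfies BQ if its completion does.
\end{theorem}

\begin{proof}
By (\ref{popescu}), $P$ becomes extended over a smooth $A$-algebra $A_1$ which
maps to $A'$. The map $\Spec A_1\to\Spec A$ is surjective, because
$\Spec A'\to\Spec A$ is. A smooth surjection has a section over a faithfully
flat \'etale extension of $A$ (\cite{EGA}, 17.16.3). Thus $P$ becomes extended
over such an extension, and (\ref{etale}) applies.
\end{proof}

\begin{theorem}\label{complete}
Assume that, for every prime $p$, all complete regular local rings with
residue field $\overline{\BF}_p$ satisfy BQ. Then all regular rings satisfy
BQ.
\end{theorem}

\begin{proof}
By (\ref{patch}) and (\ref{popescu}), it is enough to consider regular local
rings essentially of finite type over $\BZ$. Since the regular locus is open,
such a ring is a localization of a regular $\BZ$-algebra of finite type. By
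(\ref{roitman}) and (\ref{patch}), we need only treat the local ring $A$ of
such an algebra at a maximal ideal. Then $A$ is excellent and has a finite
residue field.

Let $A'$ be the completion of the strict henselization of $A$. It is a
complete regular local ring with residue field $\overline{\BF}_p$, and
$A\to A'$ is faithfully flat and regular. Now apply (\ref{regular}).
\end{proof}

\begin{remark}\label{open}
We close with what remains to be done. By (\ref{complete}), (\ref{LP}) and the
Cohen structure theorem, Conjecture \ref{conj} is now a question about the
rings
$$W(\overline{\BF}_p)[[x_1,\ldots,x_d]]/(p-f),\qquad
f\in(p,x_1,\ldots,x_d)^2 .$$
Theorem \ref{A} answers it when $f$ is a unit times a monomial in the $x_i$
with some exponent prime to $p$. Our argument does not cover every unit when
all the exponents are divisible by $p$. Nor does it cover a general $f$, for
which there need not be a line that can be contracted as in (\ref{down}).

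By de Jong's theorem \cite{dJ}, an integral separated scheme, flat and of
finite type over a complete discrete valuation ring, has an alteration which
is semistable over a finite extension of that ring. By Theorem \ref{A}, every
affine open subset of the alteration satisfies BQ. What is missing for the
full conjecture is therefore a descent statement for alterations of regular
schemes, of which (\ref{etale}) is the \'etale case. We have not been able to
prove it.
\end{remark}

\begin{thebibliography}{99}

\bibitem{An} M. Andr\'e, \emph{Localisation de la lissit\'e formelle},
Manuscripta Math. 13 (1974), 297--307.

\bibitem{Bass} H. Bass, \emph{Some problems in ``classical'' algebraic
$K$-theory}, in: Algebraic $K$-theory II, Lecture Notes in Math. 342,
Springer, 1973, 3--73.

\bibitem{BK} S. M. Bhatwadekar and M. K. Keshari, \emph{A question of Nori:
projective generation of ideals}, $K$-Theory 28 (2003), 329--351.

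\bibitem{BLR} S. M. Bhatwadekar, H. Lindel and R. A. Rao, \emph{The
Bass--Murthy question: Serre dimension of Laurent polynomial extensions},
Invent. Math. 81 (1985), 189--203.

\bibitem{Ce} K. \v{C}esnavi\v{c}ius, \emph{Problems about torsors over regular
rings}, Acta Math. Vietnam. 47 (2022), 39--107.

\bibitem{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations},
Publ. Math. IH\'ES 83 (1996), 51--93.

\bibitem{FP} R. Fedorov and I. Panin, \emph{A proof of the Grothendieck--Serre
conjecture on principal bundles over regular local rings containing infinite
fields}, Publ. Math. IH\'ES 122 (2015), 169--193.

\bibitem{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie
alg\'ebrique IV, quatri\`eme partie}, Publ. Math. IH\'ES 32 (1967).

\bibitem{Gu} J. Gubeladze, \emph{Anderson's conjecture and the maximal monoid
class over which projective modules are free}, Math. USSR Sb. 63 (1989),
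165--180.

\bibitem{vdK} W. van der Kallen, \emph{Descent for the $K$-theory of
polynomial rings}, Math. Z. 191 (1986), 405--415.

\bibitem{Ke} M. K. Keshari, \emph{Complete Intersection Ideals and a Question
of Nori}, Ph.D. thesis, University of Mumbai, 2004.

\bibitem{Lam} T. Y. Lam, \emph{Serre's Problem on Projective Modules},
Springer, 2006.

\bibitem{Li} H. Lindel, \emph{On the Bass--Quillen conjecture concerning
projective modules over polynomial rings}, Invent. Math. 65 (1981), 319--323.

\bibitem{Mi} J. Milnor, \emph{Introduction to Algebraic $K$-Theory}, Ann. of
Math. Studies 72, Princeton University Press, 1971.

\bibitem{Po1} D. Popescu, \emph{General N\'eron desingularization and
approximation}, Nagoya Math. J. 104 (1986), 85--115.

\bibitem{Po2} D. Popescu, \emph{Polynomial rings and their projective
modules}, Nagoya Math. J. 113 (1989), 121--128.

\bibitem{Po3} D. Popescu, \emph{On a question of Swan}, with an appendix by
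K. \v{C}esnavi\v{c}ius, Algebr. Geom. 6 (2019), 716--729.

\bibitem{Q} D. Quillen, \emph{Projective modules over polynomial rings},
Invent. Math. 36 (1976), 167--171.

\bibitem{Rao} R. A. Rao, \emph{The Bass--Quillen conjecture in dimension three
but characteristic $\neq2,3$ via a question of Suslin}, Invent. Math. 93
(1988), 609--618.

\bibitem{Ro} M. Roitman, \emph{On projective modules over polynomial rings},
J. Algebra 58 (1979), 51--63.

\bibitem{St} The Stacks Project Authors, \emph{The Stacks Project}.

\bibitem{Su} A. A. Suslin, \emph{Projective modules over a polynomial ring are
free}, Soviet Math. Dokl. 17 (1976), 1160--1164.

\end{thebibliography}

\end{document}
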